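\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Zi}{\mathbb{Z}}
\newcommand{\Sph}[1]{\mathbb{S}^{#1}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\spinc}{spin$^c$}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\eps}{\varepsilon}

\title{Existence of pencils on 4--manifolds:\\ Lefschetz at all points but one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed oriented $4$--manifold with $b_2^+>0$ carries a pencil that is a Lefschetz pencil except at one isolated critical point. We also determine which Chern classes and singularities can occur. A pencil obeys the adjunction inequality along its fiber class exactly when the links of its singularities are tight. Wherever the inequality fails, all overtwisted singularities allowed by an index formula are realized.

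As a consequence, we characterize the $4$--manifolds that admit achiral Lefschetz pencils, and find the further obstructions predicted by Scorpan. On an indefinite manifold with $b_2\geq 3$, two negative critical points always suffice.
\end{abstract}

\noindent{\small\textbf{AMS Classification}\quad 57K43; 57R30, 57K33\\
\textbf{Keywords}\quad Lefschetz pencil, four-manifold, singular foliation, adjunction inequality}

\section{Introduction}

Singular foliations of $4$--manifolds are plentiful: Scorpan \cite{Sc} showed that their existence is a matter of characteristic classes. Lefschetz pencils have the same singularities, yet they exist only on symplectic manifolds \cite{Do,GS}. This paper shows that, as soon as $b_2^+>0$, the whole difficulty can be concentrated at a single point.

\subsection{Summary}

(Throughout, $M$ is a smooth, closed, connected, oriented $4$--manifold. A \emph{surface} in $M$ is closed, connected, oriented and smoothly embedded.)

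A Lefschetz pencil is a map $f\colon M\setminus B\to\CP^1$, with $B$ finite and non-empty, that looks like $z_1/z_2$ at the points of $B$ and like $z_1z_2$ at its critical points, in charts compatible with the orientation. Its fibers have positive square, so $b_2^+(M)>0$. On a general manifold with $b_2^+>0$, Auroux, Donaldson and Katzarkov \cite{ADK} built \emph{broken} pencils. These have circles of critical points, across which the genus of the fibers jumps.

We prove that no circles are needed. \emph{Every $M$ with $b_2^+>0$ has a pencil with finitely many critical points, all but one of them Lefschetz} (Theorem \ref{thm-one}). The remaining point is a cone on a fibered link in $\Sph3$, and so it has an associated contact structure.

The theory divides according to this contact structure. If all the links of a pencil are tight, then $M$ is symplectic and the adjunction inequality holds on multiples of the fiber (Theorem \ref{thm-tight}). If some link is overtwisted, the inequality fails there. Our main result (Theorem \ref{thm-exist}) says that this failure, together with an index formula, is also \emph{sufficient} for the pencil to exist.

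For the proof, we cut $M$ into a concave and a convex piece and match the open books on their boundaries, as Gay and Kirby did in \cite{GK2}. The matching requires stabilizations. On the concave side these were obtained in \cite{GK2} by adding circles of critical points. The key step here is that every positive stabilization can be obtained instead by \emph{doubling the degree} of the pencil, which adds only Lefschetz singularities.

Section \ref{sec-statements} states the results and Section \ref{sec-context} compares them with earlier work. The proofs are in Section \ref{sec-proofs}, except for two computations left to Section \ref{sec-appendix}.

\subsection{Why pencils?}

Two problems are raised in \cite{Sc}. The first is Kronheimer's conjecture that taut foliations, perhaps with singularities, bound the genus of embedded surfaces. For foliations by the fibers of a pencil, we identify the singularities that can be allowed.

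The second is the existence of \emph{achiral} Lefschetz pencils, in which the charts may reverse orientation. Scorpan noticed that the known obstruction, due to Gompf and Stipsicz, already obstructs foliations, and he expected that pencils should meet others. Theorem \ref{thm-achiral} gives a necessary and sufficient condition.

\section{Statements}\label{sec-statements}

(We identify $H_2(M;\Zi)$ with $H^2(M;\Zi)$. A \emph{characteristic} class is an integral lift of $w_2(M)$.)

For a characteristic class $c$ and a surface $S$, put
\[ m(c)=\tfrac14\bigl(2\chi(M)+3\sigma(M)-c^2\bigr),\qquad
   \ex_c(S)=\chi(S)+S\cdot S-c\cdot S .\]
The \emph{excess} $\ex_c(S)$ is an even integer, and the adjunction inequality for $c$ reads $\ex_c(S)\leq0$.

\subsection{Singularities}

As in \cite{GK2}, we view an open book on a closed connected $3$--manifold as a map to a closed disk $D$. On a non-empty union of solid tori $\Sph1\times D$ it is the projection. On the rest it is a bundle over $\partial D$, whose fiber is the page. A $4$--manifold bounded by an open book has corners where these two parts meet.

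By a \emph{singularity} we mean a critical point $p$ of a smooth map $f$, together with a \emph{Milnor ball}: a $4$--ball $U$ containing no other critical point, such that $f(U)$ is a disk and $f|_{\partial U}$ is an open book. Every open book on $\Sph3$ occurs. One takes the cone $rx\mapsto e^{-1/r}\pi(x)$ on a smoothing $\pi\colon\Sph3\to D$ of the open book, compare \cite{KN}. We call $p$ \emph{tight} or \emph{overtwisted} according to the contact structure supported by $f|_{\partial U}$.

The homotopy class of that plane field is recorded by an integer $\lambda(p)$, Rudolph's enhancement of the Milnor number \cite{NR}; its definition is recalled in Section \ref{sec-classes}. A \emph{Lefschetz point} $z_1z_2$ is tight and has $\lambda=0$. A \emph{negative point} $z_1\bar z_2$ is overtwisted and has $\lambda=1$. Overtwisted singularities exist with every value of $\lambda$.

A \emph{pencil} is a smooth map $f\colon M\setminus B\to\CP^1$, with $B$ finite and non-empty, which is $z_1/z_2$ in an orientation-preserving chart at each \emph{base point} in $B$, and whose critical points are finitely many singularities. Its fibers are taken to include $B$, and a regular fiber $F$ is a surface with $F\cdot F=\#B$. As in \cite{Go2}, we require that
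\begin{itemize}
\item[$(*)$] if $P\subset F$ is a page of the Milnor ball of a critical point, then each component of $F\setminus P$ contains a base point.
\end{itemize}
The fibers form a singular foliation $\mathcal F$, and the \emph{Chern class} of $f$ is $c_f=e(T_{\mathcal F})+e(N_{\mathcal F})$.

\subsection{Main existence results}

\begin{theorem}[One bad point]\label{thm-one}
The manifold $M$ admits a pencil in which all critical points but one are Lefschetz if and only if $b_2^+(M)>0$. The fiber can be chosen to represent a positive multiple of any given class of positive square.
\end{theorem}

This is a special case of the following.

\begin{theorem}[Existence Theorem]\label{thm-exist}
Let $c$ be characteristic, let $a\in H_2(M;\Zi)$ have $a\cdot a>0$, and let $p_1,\dots,p_r$ be singularities, at least one of them overtwisted. Consider pencils with Chern class $c$, with fiber a positive multiple of $a$, and whose critical points are $p_1,\dots,p_r$ and some number of Lefschetz points. Such a pencil exists if and only if
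\begin{enumerate}
\item[\rm(i)] $\sum\lambda(p_i)=m(c)$, and
\item[\rm(ii)] some surface $S$ representing a positive multiple of $a$ has $\chi(S)+S\cdot S>c\cdot S$.
\end{enumerate}
\end{theorem}

Without an overtwisted singularity, the second condition is reversed:

\begin{theorem}[Tight pencils]\label{thm-tight}
For a pencil $f$ with fiber $F$, the following are equivalent:
\begin{enumerate}
\item[\rm(1)] all the critical points of $f$ are tight;
\item[\rm(2)] $M$ has a symplectic form $\omega$ with $[\omega]=[F]$ and $c_1(\omega)=c_f$;
\item[\rm(3)] every surface $S$ representing a positive multiple of $[F]$ has $\chi(S)+S\cdot S\leq c_f\cdot S$.
\end{enumerate}
\end{theorem}

\subsection{Achiral pencils}

An \emph{achiral Lefschetz pencil} \cite[\S8.4]{GS} has a non-empty set of base points $z_1/z_2$, and critical points $z_1z_2$, in charts of either orientation. Condition $(*)$ is not imposed.

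\begin{theorem}[Achiral pencils]\label{thm-achiral}
The manifold $M$ admits an achiral Lefschetz pencil if and only if, for one of its two orientations, one of the following holds:
\begin{enumerate}
\item[\rm(1)] $M$ is diffeomorphic to $\Sph4$;
\item[\rm(2)] $M$ is symplectic;
\item[\rm(3)] there are a characteristic class $c$ with $c^2<2\chi(M)+3\sigma(M)$ and a surface $S$ with $S\cdot S>0$ and $\chi(S)+S\cdot S>c\cdot S$.
\end{enumerate}
\end{theorem}

Condition (3) always holds when the intersection form is indefinite. In that case we can also say how little achirality is needed.

\begin{corollary}[One or two negative points]\label{cor-two}
Let $M$ be indefinite with $b_2(M)\geq3$, and let $a\cdot a>0$. For every $m\geq1$ with $m\equiv 1-b_1+b_2^+\pmod 2$, some positive multiple of $a$ is the fiber of an achiral Lefschetz pencil with only positive base points and exactly $m$ negative critical points.
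\end{corollary}

The parity condition is necessary. So on these manifolds the least number of negative singularities in an achiral Lefschetz pencil is $0$ if $M$ is symplectic, $1$ if $1-b_1+b_2^+$ is odd, and $2$ otherwise. In particular, each of them is described by a factorization of a boundary multitwist into Dehn twists, at most two of which are left-handed.

\subsection{Restrictions}

For definite manifolds, Theorem \ref{thm-achiral} contains an obstruction that Betti numbers do not detect.

\begin{example}\label{ex-fake}
Let $Z$ be a fake projective plane \cite{Mu}, and let $Y$ be a spun Poincar\'e sphere, a homology $4$--sphere with fundamental group of order $120$. The manifolds $\CP^2\#Y$ and $Z\#Y$ have the same Betti numbers and intersection form, and both carry singular foliations by \cite{Sc}. The first admits an achiral Lefschetz pencil, and the second does not (see Section \ref{sec-appendix}). By Theorem \ref{thm-one}, both admit pencils with one bad point.
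\end{example}

\begin{remark}
We get no bound on the multiple of $a$ in these results. Also, for a definite manifold, condition (3) of Theorem \ref{thm-achiral} is a question about minimal genus, which we do not decide in general.
\end{remark}

\section{Context}\label{sec-context}

\subsection{Broken and achiral pencils}

After \cite{ADK} and \cite{GK2}, broken Lefschetz fibrations were shown to exist on all closed oriented $4$--manifolds \cite{AKa,Ba1,Le}. Without circles of critical points, Etnyre and Fuller \cite{EF} obtained achiral Lefschetz fibrations after a surgery on a circle, which changes the manifold. Their construction does not control the number of negative points. On the side of obstructions there is:

\begin{theorem}[R.\ Gompf \& A.\ Stipsicz {\cite[8.4.13]{GS}}]
If $M$ is positive definite and has an achiral Lefschetz pencil with $m$ negative singularities, then $m\leq1-b_1(M)+b_2(M)$.
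\end{theorem}

Fibrations whose singularities are cones on fibered links were studied by Funar \cite{Fu}, who derived obstructions from index formulas such as (i). The idea that one overtwisted point makes symplectic geometry flexible appears, in dimensions above four, in the work of Eliashberg and Murphy \cite{EM}.

\subsection{Minimal genus}

Kronheimer's conjecture, as stated in \cite{Sc}, asks for $\ex_c(S)\leq0$ when $c$ is the Chern class of a taut foliation and $S$ has positive genus. Suppose that $b_2^+>1$. By Theorem \ref{thm-tight} and the adjunction inequality for symplectic manifolds \cite{OS}, a pencil satisfies this bound for all such $S$ if and only if its critical points are tight. (Lemma \ref{lem-multiple} turns any violation of (3) into one of positive genus.) The singularities of ``positive type'' in \cite{Sc} are, among ours, those with $\lambda=0$. Some of them are overtwisted, so positive type is too weak a requirement.

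\subsection{Borrowed ideas}

Building $M$ from the neighborhood of a surface of positive square, with the help of overtwisted contact structures, goes back to Gay and Kirby \cite{GK1}. Matching open books through the theorems of Giroux and Eliashberg is the method of \cite{EF,GK2}. Our Lemma \ref{lem-filling} is a variant of the constructions in \cite{AO,EF}. Degree doubling of closed pencils is due to Auroux--Katzarkov \cite{AK} and Smith \cite{Sm}; see also \cite{Ba2}. What we add is its use to realize prescribed stabilizations on a fixed concave piece, and the use of a compressing disk to make that piece overtwisted.

\section{Proofs}\label{sec-proofs}

We make critical values distinct, by a small perturbation, whenever this is convenient. A Milnor ball can be shrunk to lie over an arbitrarily small disk. We write $\nu S$ for a closed tubular neighborhood of $S$.

\subsection{The theorems of Giroux and Eliashberg}

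\begin{theorem}[E.\ Giroux \cite{Gi}; see also \cite{BHH,LV}]\label{thm-giroux}
Every contact structure on a closed $3$--manifold is supported by an open book. Two open books that support isotopic contact structures become isotopic after positive stabilizations.
\end{theorem}

\begin{theorem}[Y.\ Eliashberg \cite{El1,El2}]\label{thm-eli}
Each homotopy class of oriented plane fields on a closed oriented $3$--manifold contains exactly one isotopy class of overtwisted contact structures. Up to isotopy, $\Sph3$ has exactly one tight contact structure.
\end{theorem}

We also use these standard facts, for which see \cite{Et,EF}. A non-separating curve on a page can be made Legendrian, with contact framing equal to the page framing. After positive stabilizations, any Legendrian link lies on a page, with the two framings equal and each component homologically non-trivial in the page. Contact $(-1)$--surgery on such a curve composes the monodromy with a right-handed twist, and contact $(+1)$--surgery with a left-handed one.

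\subsection{Characteristic classes}\label{sec-classes}

Away from its singular points, $f$ splits the tangent bundle into two oriented plane bundles, and so defines an almost-complex structure $J_f$. The associated \spinc--structure $\sss_f$ extends uniquely over these finitely many points, and has Chern class $c_f$. Its bundle $S^+$ of positive spinors has a canonical section $\psi_f$, defined and non-zero off the singular points.

By definition, the index of $\psi_f$ at a singularity $p$ is $-\lambda(p)$. At a positive base point or a Lefschetz point, $J_f$ is homotopic to the complex structure of the chart, and the index is zero. Since $c_2(S^+)=-m(c_f)$, every pencil has
\begin{equation}\label{eq-index}
\textstyle\sum_p\lambda(p)=m(c_f).
\end{equation}
For an achiral Lefschetz pencil, $m(c_f)$ is the number of negative base points and negative critical points \cite[8.4.12]{GS}.

Along a hypersurface on which $f$ is an open book, the complex tangencies of $J_f$ are homotopic to the supported contact structure \cite{EF,GK2}. So $\lambda$ identifies the homotopy classes of plane fields on $\Sph3$ with $\Zi$. By Theorems \ref{thm-giroux} and \ref{thm-eli}, every integer is $\lambda(p)$ for some overtwisted $p$.

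Suppose that a closed regular fiber $F$ has $b_+$ positive and $b_-$ negative base points, so that $F\cdot F=b_+-b_-$. The radial vector field trivializes $T_{\mathcal F}$ near each base point, whence $e(T_{\mathcal F})\cdot F=\chi(F)-b_+-b_-$. Also $e(N_{\mathcal F})=2[F]$. Therefore
\begin{equation}\label{eq-adj}
\ex_{c_f}(F)=2b_- .
\end{equation}

\subsection{Fillings and caps}

Let $M=W\cup V$ be cut along a connected hypersurface, always oriented as $\partial W$. Fix an open book $\partial W\to D\subset\CP^1$ with page $P$.

A \emph{filling} is an extension $W\to D$ whose critical points are finitely many interior singularities. We require that, in a fiber, each component of the complement of a page of a Milnor ball reaches the boundary. For a Lefschetz point, this says that the vanishing cycle is homologically non-trivial. A positive stabilization of a filled open book is again filled: add a $1$--handle to the fibers, then a cancelling Lefschetz $2$--handle \cite[\S2]{EF}. This preserves the \spinc--structure.

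A \emph{cap} is an extension $f\colon V\setminus B\to\CP^1$, with base points and critical points as in a pencil (including $(*)$), such that:
\begin{itemize}
\item no critical value lies in $D$, and $f$ extends as a submersion to a collar of $\partial W$ in $W$, taking the collar into $D$;
\item in the closed fiber $F=P\cup C$ over a point of $\partial D$, each component of the \emph{outside} $C$ contains a base point.
\end{itemize}
Thus the fibers of a cap are closed outside $D$, and are copies of $C$ over the interior of $D$.

A filling and a cap of isotopic open books glue to a pencil on $M$, compare \cite[\S2]{GK2}. Conversely, deleting from a pencil a Milnor ball that lies over a small disk leaves a cap.

\begin{example}\label{ex-standard}
Let $F$ be a surface with $F\cdot F=b>0$, and regard its normal bundle as a Hermitian line bundle. Let $t$ be the tautological section over the total space. Choose a section $v$ with exactly $b$ zeros, each modeled on $z\mapsto z$. For small $\delta$, the map $f=v/t$ is a cap on the disk bundle
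\[ \{\,|t|\leq\max(1,|v|/\delta)\,\}\cong\nu F ,\]
with $D=\{|w|\leq\delta\}$ and no critical points. The page over $w=\delta$ is $\{t=v/\delta,\ |v|\geq\delta\}$, and the outside consists of $b$ disks around the base points.
\end{example}

\subsection{Doubling the degree}

\begin{lemma}\label{lem-double}
Let $f$ be a cap with $b$ base points, and $F$ its fiber over $w_0\in\partial D$. Let $\Sigma\supset P$ be the complement in $F$ of small disks around the base points. Then $f$ can be changed, near another regular fiber, into a cap $f'$ of the same open book such that:
\begin{enumerate}
\item[\rm(a)] $f'$ has $4b$ base points, fiber class $2[F]$ and the same \spinc--structure, and its critical points are those of $f$ together with some Lefschetz points;
\item[\rm(b)] the fiber of $f'$ over $w_0$ is $\Sigma\cup_\partial\Sigma'$, where $\Sigma'\cong\Sigma$ contains all the base points.
\end{enumerate}
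If $\gamma\subset\Sigma$ is a properly embedded arc joining two different boundary circles, we can also arrange that:
\begin{enumerate}
\item[\rm(c)] for some path that starts at $w_0$ and then stays outside $D$, one of the new Lefschetz points has vanishing cycle $\gamma\cup\gamma'$, where $\gamma'$ is an arc in $\Sigma'$ that misses the base points.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{A. The model.}
Let $X$ be a closed surface of the same genus as $F$. Choose a branched covering $y\colon X\to\CP^1$ with exactly $b$ poles, all double, and with local degree at most two everywhere. If $b=1$, take a hyperelliptic covering. If $b\geq2$, take the square of a simple $b$--fold branched covering for which $0$ and $\infty$ are regular values. Give $X$ the complex structure that makes $y$ holomorphic. After adding a constant, no critical value of $y$ lies in $[-1,1]$.

Let $Q$ be the set of poles, $L=\mathcal O(Q)$, and $v$ the section of $L$ with simple zeros at $Q$. Then $\rho=yv^2$ is a holomorphic section of $L^2$, non-zero on $Q$. On the total space of $L$, with tautological section $t$, consider
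\[ g=\frac{vt+\rho}{t^2-v^2}=\frac{s+y}{s^2-1},\qquad s=t/v .\]
Over $X\setminus Q$, the numerator and denominator vanish together where $s=\pm1$ and $y=\mp1$. These are $4b$ transverse intersections, hence positive base points. The critical points over $X\setminus Q$ are given by
\[ dy=0,\qquad s^2+2ys+1=0 .\]
Since $y\neq\pm1$ there, the roots in $s$ are simple, and the Hessian is diagonal and non-degenerate. The critical value is $1/(2s)$. Over a point of $Q$ we have $g=\rho/t^2$, which is regular for $t\neq0$. At $t=0$, the function $1/g=(t^2-v^2)/(vt+\rho)$ has a non-degenerate critical point. So $g$ has finitely many critical points, all Lefschetz, and $0$ is not a critical value.

Each irreducible component of a singular fiber of $g$ is a compact curve in $L$, so it is homologous to a positive multiple of the zero section. It therefore meets the other compact fibers, and contains a base point.

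\smallskip
\textbf{B. A vanishing cycle.}
For $w\neq0,\infty$, the fiber of $g$ over $w$ is $wt^2-vt-(\rho+wv^2)=0$, with discriminant $v^2(1+4wy+4w^2)$. It is the double cover of $X$ branched at the $2b$ points where
\[ y=\theta(w),\qquad \theta(w)=-w-\frac1{4w} .\]
The map $\theta$ takes $\{|w|<\frac12\}$ biholomorphically onto $\CP^1\setminus[-1,1]$, and $\theta(0)=\infty$.

Suppose $b\geq2$. Join $\infty$ to the finite critical values of $y$ by embedded paths in $\CP^1\setminus[-1,1]$, disjoint except at $\infty$. The preimage of their union is a connected graph, since its complement in $X$ is a union of open disks. Hence one of the paths has two lifts that start at \emph{different} poles and end at the same critical point. These lifts form an embedded arc $\gamma_0\subset X$.

Write this path as $\theta(\ell)$, where $\ell$ runs in $\{|w|<\frac12\}$ from $0$ to a critical value of $g$. We may take $\ell$ to be straight near $0$. As $w$ moves along $\ell$, two branch points move along $\gamma_0$ from its ends, and collide. So the vanishing cycle over $w\in\ell$ is the full preimage of the subarc of $\gamma_0$ between those two branch points. It misses the base points, because these lie over $y=\pm1$.

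\smallskip
\textbf{C. Inserting the model.}
After a M\"obius transformation, $\infty$ is a regular value of $f$, outside $D$ and outside the images of the Milnor balls. Choose an embedded path $\kappa$ of regular values from $w_0$ to $\infty$ that does not return to $D$. If $\gamma$ is given, let $\kappa$ end along the ray that contains the beginning of $\ell$. Transport along $\kappa$ takes $\gamma$ to an arc joining two base points of the fiber $F_\infty$. Any two such arcs are equivalent, so there is an orientation-preserving diffeomorphism $(F_\infty,B)\to(X,Q)$ that takes this arc to $\gamma_0$. If no $\gamma$ is given, use any such diffeomorphism.

Up to isotopy, this diffeomorphism extends to an identification of a neighborhood of $F_\infty$ with a neighborhood of the zero section of $L$, in which $f=v/t$. Near the base points, match the charts $(z_1,z_2)$ with $(v,t)$; this uses their positivity. Elsewhere $1/f$ and $t/v$ are submersions, and we extend by parallel transport. Choose a metric on $L$ so that the neighborhood contains $\{|t|\leq1\}$.

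Now choose constants $R$, $r$ and $\eps$, in this order. Take $R$ so large that $\{|w|<R\}$ contains $D$ and the critical values of $f$, that $\kappa$ is radial where $|w|\geq R$, and that $|v|<R/2$ on $X$. Take $r<1$ so small that $\{|t|\leq r\}$ misses the Milnor balls, that $\{|v|\leq rR\}$ consists of $b$ small disks, and that $\gamma_0$ meets their complement $X^\circ$ in a single arc. Over $|w|\leq R$, the hypersurface $|t|=r$ then cuts each fiber transversely, removing $b$ disks around the base points. Let $\beta(|t|)$ be a cut-off function equal to $1$ for $|t|\leq r/3$ and to $0$ for $|t|\geq2r/3$. For small $\eps>0$, define
\[ f'=\frac{vt+\eps\beta\rho}{t^2-\eps^2\beta v^2} \]
on $\{|t|\leq1\}$, and $f'=f$ elsewhere.

On $\{r/3\leq|t|\leq1\}$ the map $f'$ is $C^1$--close to $f$, so it is a submersion. On $\{|t|\leq r/3\}$ it equals $g_\eps(x,t)=\eps^{-1}g(x,t/\eps)$. All the base points and critical points of $g_\eps$ have $|t|=O(\eps)$, and its critical values lie outside $\{|w|\leq R\}$. Deforming $\beta$ linearly to the constant $1$ is a $C^1$--small change on $\{r/3\leq|t|\leq1\}$ and creates no singular points. So over $|w|\geq R$ the fibers and vanishing cycles of $f'$ are those of $g_\eps$, up to a small isotopy.

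Let $w_1$ be the point of $\kappa$ with $|w_1|=R$. The fiber of $g_\eps$ over $w_1$ has two sheets over $X^\circ$. On the first, $t=v/w_1+O(\eps)$, so this sheet is the old surface $\Sigma$. On the second, $t=O(\eps)$. Over each of the $b$ disks there are two branch points, and the fiber is an annulus. The second sheet and the annuli form a surface $\Sigma'\cong\Sigma$, which contains all the base points. By part B, the vanishing cycle for the path $\eps^{-1}\ell$, starting from $w_1$, crosses $\Sigma$ in the single arc lying over $\gamma_0\cap X^\circ$.

Transport back to $w_0$ along $\kappa$, preserving the hypersurface $|t|=r$. Outside this hypersurface we can use the transport for $f$. This proves (b), and also (c), after an isotopy of the vanishing cycle.

\smallskip
\textbf{D. The remaining claims.}
Condition $(*)$ for the new critical points was checked in part A. For the old ones, and for the outside $C$, every component that contained a base point is now attached to $\Sigma'$. So $f'$ is a cap, and its outside is connected.

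The new fiber $F'$ has class $2[F]$ and $\chi(F')=2\chi(F)-2b$. By \eqref{eq-adj}, $c_{f'}\cdot F=c_f\cdot F$. The two \spinc--structures agree outside a neighborhood of $F_\infty$, so they differ by a multiple of $[F]$. Since $F\cdot F\neq0$, this multiple is zero.
\end{proof}

\subsection{Stabilizing a cap}

\begin{proposition}[Stabilization]\label{prop-stab}
If an open book on $\partial W$ has a cap, then so does every positive stabilization of it, on the same manifold $V$. The new cap has the same \spinc--structure, and the same critical points apart from added Lefschetz points. Its fiber class is a positive multiple of the old one.
\end{proposition}

\begin{proof}
It is enough to treat one stabilization, along an arc $\gamma_P\subset P$. After applying Lemma \ref{lem-double} once, the outside $C$ is connected and contains at least two base points. Extend $\gamma_P$ by two disjoint arcs in $C$ to an arc $\gamma\subset\Sigma$ that joins two different boundary circles. Apply the lemma again. We get a vanishing cycle $\alpha=\gamma\cup\gamma'$ with $\alpha\cap P=\gamma_P$.

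We now move this critical point from $V$ to $W$. Let $H$ be a thin band around the part of $\alpha$ outside $P$, missing the base points. Over $D$ the cap is a trivial bundle, so we can add $H\times D$ to $W$. This attaches a $1$--handle to $W$, and the band $H$ to the page. Next enlarge $D$ to a disk $D'$ by adding a thin neighborhood of the vanishing path. Over the added region the fibration is a product away from a neighborhood of the thimble, and $\alpha\subset P\cup H$. We can therefore add to $W$ a subfibration with fiber $P\cup H$ that contains the critical point. This attaches a $2$--handle along $\alpha$, with framing one less than the page framing.

The two handles cancel, and they are the pair that defines the positive stabilization along $\gamma_P$. So an isotopy of $M$ takes the enlarged piece $W'$ back to $W$, and takes the open book $\partial W'\to D'$ to the required stabilization.

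The new outside is the union of $C\cap\Sigma$ cut along two arcs and of $\Sigma'$ cut along $\gamma'$. Each of these three cuts joins different boundary circles. So the outside is connected, and it contains the base points. Hence the map is a cap on the complement of $W'$.
\end{proof}

\subsection{Choosing the fiber}

\begin{lemma}\label{lem-multiple}
Let $S\cdot S>0$. For all large $k$ there is a surface $S_k\subset\nu S$ of class $k[S]$, with $\ex_c(S_k)=k\ex_c(S)$ for every $c$, such that $\nu S$ is obtained from $\nu S_k$ by attaching handles of index at least $2$.
\end{lemma}

\begin{proof}
This is the Andreotti--Frankel argument. Make the normal bundle of $S$ a holomorphic line bundle $L$, with a metric of positive curvature. For large $k\geq3$, choose a holomorphic section $\rho$ of $L^k$ with simple zeros and $|\rho|<1$. Let $S_k=\{t^k=\rho\}$. This is a $k$--fold cover of $S$, totally ramified at $k\,S\cdot S$ points. So it is connected, and $\chi(S_k)=k\chi(S)-k(k-1)S\cdot S$, which gives the excess.

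On $L\setminus S_k$ consider the positive function
\[ \varphi=k\log(1+|t|^2)-\log|t^k-\rho|^2 .\]
Locally $|t|^2=|z|^2e^{-u}$ with $u$ strictly subharmonic, and $\varphi$ is $k\log(e^u+|z|^2)$ plus a pluriharmonic function. Hence $\varphi$ is strictly plurisubharmonic. At infinity, $\varphi=k|t|^{-2}+O(|t|^{-3})$, and its radial derivative is negative. So $S_k\cup\{\varphi\geq A\}$ is a disk bundle over $S$ for small $A>0$, and is a tubular neighborhood of $S_k$ for large $A$. Between these levels, a Morse perturbation of $\varphi$ has indices at most $2$. Then $-\varphi$ has indices at least $2$.
\end{proof}

A \emph{compressing disk} for a surface $F$ is an embedded disk $\Delta$ that meets $F$ only along $\partial\Delta$, and normally there, such that the normal field of $\partial\Delta$ in $F$ extends to a nowhere-zero normal field of $\Delta$. A neighborhood of $\Delta$ is a $2$--handle attached to $\nu F$, which we call a \emph{compressing handle}.

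\begin{lemma}\label{lem-fiber}
Let $S\cdot S>0$ and $\ex_c(S)>0$. Then some positive multiple of $[S]$ is represented by a surface $F$ with $\ex_c(F)=0$, such that $M$ is obtained from $\nu F$ by attaching handles of index at least $2$. The first of these can be taken to be a compressing handle along a non-separating curve.
\end{lemma}

\begin{proof}
Build $M$ from $\nu S$ with no $0$--handles and, say, $n$ handles of index $1$. By Lemma \ref{lem-multiple}, $M$ is also built from $\nu S_k$ with no $0$--handles and $n$ handles of index $1$. The excess of $S_k$ grows with $k$, while $n$ stays fixed. Take $k$ large and add cancelling pairs, so that there are exactly $\frac12\ex_c(S_k)\geq1$ handles of index $1$, attached first.

We trade these handles for genus, one at a time. Let $G$ be the current surface. Thicken the core of a $1$--handle to a solid tube $T=[0,1]\times D^2$ that meets $G$ in its two end disks, in such a way that surgery along $T$ gives an oriented surface $G^+$. The complex $G\cup T$ collapses, from the side of $T$, onto $G\cup([0,1]\times0)$. It also collapses, from the two end disks, onto $G^+\cup(\frac12\times D^2)$. By uniqueness of regular neighborhoods, $\nu G$ with the $1$--handle is isotopic to $\nu G^+$ with a compressing handle along a non-separating curve. Move the feet of the other $1$--handles off this $2$--handle, and repeat.

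Each step keeps the homology class, removes one $1$--handle, and lowers the excess by $2$. The last step gives $F$ and its compressing handle.
\end{proof}

\subsection{Two overtwisted halves}

\begin{lemma}\label{lem-cap}
Let $F\cdot F>0$, and let $V$ be $\nu F$ together with a compressing handle along a non-separating curve. Then $V$ carries a cap whose open book is overtwisted and whose critical points are all Lefschetz. Its fiber class is a positive multiple of $[F]$, and its Chern class takes the value $\chi(F)+F\cdot F$ on $F$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the compressing disk. Since $F\setminus\partial\Delta$ is connected, the section $v$ of Example \ref{ex-standard} can be chosen to point into $\Delta$ along $\partial\Delta$. The attaching circle $\Lambda$ of the handle then lies on a page, and its framing is the page framing. Make $\Lambda$ Legendrian, and let $\Lambda'$ be a Legendrian push-off with one zigzag added. We can attach the handle along $\Lambda'$ instead, with framing one more than the contact framing. By Proposition \ref{prop-stab}, we may stabilize the cap on $\nu F$ until $\Lambda'$ lies on a page $P$, homologically non-trivially and with the contact framing as its page framing.

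Let $D^-$ be a smaller disk inside $D$. Over the annulus between them, extend the bundle of pages over $\partial D$ to a fibration with fiber $P$ and one Lefschetz point, with vanishing cycle $\Lambda'$. Add this piece to the cap. It is a Lefschetz handle turned upside down, so it attaches a $2$--handle along $\Lambda'$ with framing one more than the page framing. We have thus built a cap on $V$. The statements on its fiber and Chern class follow from \eqref{eq-adj} and Proposition \ref{prop-stab}.

The new monodromy is the old one composed with a left-handed twist along $\Lambda'$. So the new open book supports contact $(+1)$--surgery on $\Lambda'$, which is known to be overtwisted \cite{Oz}. Indeed, the surgery caps off the annulus between $\Lambda$ and $\Lambda'$, and $\Lambda$ then bounds a disk that induces its contact framing.
\end{proof}

\begin{lemma}\label{lem-filling}
Let $W$ be connected and made of handles of index at most $2$, and let $\sss$ be a \spinc--structure on $W$. Let $p_1,\dots,p_r$ be singularities, at least one overtwisted. Then $W$ carries a filling of an overtwisted open book, with \spinc--structure $\sss$, whose critical points are the $p_i$ and some Lefschetz points.
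\end{lemma}

\begin{proof}
We may assume there is a single $0$--handle. Fill it by the boundary connected sum of the Milnor balls, taken along their bindings. Add the $1$--handles of $W$ by adding bands to the fibers. This fills the $1$--handlebody $W_1$. The contact structure on $\partial W_1$ is a connected sum with an overtwisted summand.

Make the attaching link of the $2$--handles Legendrian, away from an overtwisted disk and its parallel copies. Measure rotation numbers with a trivialization of the determinant bundle over $W_1$. A zigzag changes the contact framing and the rotation number of a component by $(-1,\pm1)$. A connected sum with the boundary of an overtwisted disk changes them by $(+1,\pm1)$. So we can arrange that each attaching framing is the contact framing minus one, and we can then change each rotation number by any even integer. We keep one overtwisted disk untouched.

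Stabilize the filling positively until the link lies on a page, and attach the $2$--handles as Lefschetz handles. The boundary is the result of Legendrian surgery, and is still overtwisted. The relative Chern number of $J_f$ on each handle is the rotation number, see \cite{Go1} and \cite[\S4]{EF}. Thus changing a rotation number by $2$ changes $\sss_f$ by the class of the corresponding cocore. These classes generate $H^2(W;\Zi)$, so we can reach $\sss$.
\end{proof}

\subsection{Building the pencil}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm-exist}]
Choose a \spinc--structure $\sss$ on $M$ with Chern class $c$. By (ii), Lemma \ref{lem-fiber} gives a surface $F$. Let $V$ be the union of $\nu F$ and the compressing handle, and let $W$ be the closure of its complement. Turning the remaining handles upside down, we see that $W$ is made of handles of index at most $2$. It is connected, because $\partial V$ is.

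Put on $V$ the cap of Lemma \ref{lem-cap}, and on $W$ the filling of Lemma \ref{lem-filling} with \spinc--structure $\sss|_W$. The space $V$ is homotopy equivalent to $F$ with a disk attached along a non-separating curve. So $H_2(V;\Zi)$ is generated by $[F]$, and $H^2(V;\Zi)\cong\Zi$ by evaluation on $F$. Since $\ex_c(F)=0$, the cap has \spinc--structure $\sss|_V$.

The cap and the filling therefore give sections $\psi_V$ and $\psi_W$ of one and the same spinor bundle $S^+$, over $V$ and $W$ respectively. The indices of $\psi_V$ add up to $0$, and those of $\psi_W$ to $-\sum\lambda(p_i)$. On the connected $3$--manifold $\partial W$, two nowhere-zero sections of an oriented $4$--plane bundle differ, up to homotopy, by a single integer. Here that integer is, up to sign,
\[ c_2(S^+)+\textstyle\sum\lambda(p_i)=-m(c)+\sum\lambda(p_i), \]
which vanishes by (i). So the two open books on $\partial W$ support homotopic contact structures.

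Both are overtwisted, so they are isotopic by Theorem \ref{thm-eli}. By Theorem \ref{thm-giroux}, the open books have a common positive stabilization. It has a filling on $W$ and, by Proposition \ref{prop-stab}, a cap on $V$. Gluing them gives a pencil $f$ on $M$ with the required critical points, whose fiber is a positive multiple of $a$.

Finally, $\sss_f$ and $\sss$ agree on $W$ and on $V$. A class that vanishes on $W$ comes from $H^2(M,W)\cong H_2(V)$, so it is a multiple of $[F]$. If it also vanishes on $V$, it is zero, since $F\cdot F\neq0$. Hence $\sss_f=\sss$ and $c_f=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-one}]
The fiber of a pencil has positive square, so $b_2^+>0$ is necessary. Conversely, let a surface $S$ represent a class $a$ with $a\cdot a>0$. Take any characteristic $c_0$, and put $c=c_0-2Na$ with $N$ so large that $\ex_c(S)>0$. Choose an overtwisted singularity with $\lambda=m(c)$, and apply the construction above.
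\end{proof}

\subsection{Tight and overtwisted pencils}

Once we allow multiples of the fiber, a singularity matters only through its contact structure.

\begin{proposition}[Replacing a singularity]\label{prop-replace}
Let $p$ be a critical point of a pencil. Let $q_1,\dots,q_l$ be singularities whose contact structures have connected sum isotopic to that of $p$; for $l=0$, this means that $p$ is tight. Then $M$ has a pencil with the same Chern class, with fiber a positive multiple of the old one, and with the same critical points, except that $p$ is replaced by $q_1,\dots,q_l$ and some Lefschetz points.
\end{proposition}

\begin{proof}
Delete a Milnor ball $W$ of $p$, leaving a cap. The ball $W$ has a second filling: the boundary connected sum of the Milnor balls of the $q_i$, or the projection $D^2\times D\to D$ if $l=0$. The two open books on $\partial W$ support isotopic contact structures. Pass to a common positive stabilization, use Proposition \ref{prop-stab}, and glue. The \spinc--structure is unchanged outside a ball, hence on all of $M$.
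\end{proof}

\begin{lemma}\label{lem-three}
Let $f$ be a pencil, or an achiral Lefschetz pencil with only positive base points. If $f$ has a negative critical point, then $3[F]$ is represented by a surface $S$ with $\ex_{c_f}(S)=2$.
\end{lemma}

\begin{proof}
Let $b=F\cdot F$. We may assume that the fiber $F_0$ through the negative point contains no other critical point. It is then an immersed surface, possibly with two components, with one negative double point. Its domain has Euler characteristic $\chi(F)+2$. Add two regular fibers $F_1$ and $F_2$, and move the three into general position near the base points. This produces $3b$ positive double points.

Choose an arc in the domain of $F_0$ from a preimage of the negative double point to a point of $F_0\cap F_1$, avoiding the other double points. The two ends have opposite signs. So we can remove both by tubing the transverse sheets together along the arc, compatibly with orientations. Resolve the other $3b-1$ double points.

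The result $S$ is connected. Indeed, the component of $F_0$ containing the arc meets $F_2$, which meets $F_1$, and any second component of $F_0$ has been tubed to $F_1$. Moreover,
\[ \chi(S)=3\chi(F)+2-2-2(3b-1),\qquad S\cdot S=9b .\]
By \eqref{eq-adj} we have $c_f\cdot S=3(\chi(F)+b)$, so the excess is $2$.
\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{thm-exist}]
Condition (i) is \eqref{eq-index}. For (ii), let $p$ be an overtwisted critical point. Let $q_1$ be a negative point, and $q_2$ a singularity with $\lambda(q_2)=\lambda(p)-1$. The index $\lambda$ is additive under boundary connected sums. By Theorem \ref{thm-eli}, we may therefore apply Proposition \ref{prop-replace} to replace $p$ by $q_1$ and $q_2$. Now apply Lemma \ref{lem-three}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tight}]
We have just shown that (3) implies (1).

Assume (1). Apply Proposition \ref{prop-replace}, with $l=0$, to each non-Lefschetz point in turn. We obtain a Lefschetz pencil that satisfies $(*)$, with Chern class $c_f$ and fiber a positive multiple of $[F]$. By Gompf's theorem \cite{Go2}, its fiber class is represented by a symplectic form taming an almost-complex structure for which the fibers are holomorphic. Rescaling the form gives (2).

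Assume (2), and suppose that a surface $S$ in a positive multiple of $[F]$ has positive excess. For large $k$, so does the surface $S_k$ of Lemma \ref{lem-multiple}. By Donaldson's theorem \cite{Do}, $S_k$ is homologous, at least modulo torsion, to a connected symplectic surface, whose excess is zero. Taking $k$ sufficiently divisible removes the torsion. But symplectic surfaces minimize genus in their homology classes \cite{OS}. This contradiction proves (3).
\end{proof}

\subsection{Achiral pencils}

\begin{proof}[Proof of Theorem \ref{thm-achiral}]
The sphere $\Sph4$ has an achiral pencil, the suspension of the Hopf map. Symplectic manifolds have Lefschetz pencils \cite{Do}. In case (3) we have $m(c)\geq1$, and we apply Theorem \ref{thm-exist} with $m(c)$ negative points.

For the converse, suppose first that $M$ is indefinite. Take a surface $S$ of positive square, and a class $x$ with $x\cdot S=0$ and $x\cdot x<0$. Put $c=c_0-2N[S]+2N'x$ with $c_0$ characteristic. For large $N$ we have $\ex_c(S)>0$, and then $m(c)>0$ for large $N'$. So (3) holds.

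Otherwise, orient $M$ so that $b_2^-=0$. Let $f$ be an achiral Lefschetz pencil with fiber $F$, and put $c=c_f$.

Suppose that $F\cdot F>0$. If no singular point is negative, $M$ is symplectic \cite[10.2.28]{GS}. If one is, then $m(c)\geq1$. A surface of positive square and positive excess is then given by \eqref{eq-adj} when there is a negative base point, and by Lemma \ref{lem-three} when there is none.

Suppose that $F\cdot F=0$. Then $[F]$ is torsion and $b_+=b_-\geq1$. By \eqref{eq-adj}, $\chi(F)=2b_-$. So $F$ is a sphere with one base point of each sign, and $m(c)\geq1$. If $f$ has no critical points, the complement of two balls around the base points is an annulus bundle over $\CP^1$, hence $\Sph3\times[0,1]$. Then $M\cong\Sph4$, by Cerf's theorem that $\Gamma_4=0$. If $f$ has a critical point, the fiber through it consists of two spheres $A$ and $A'$ meeting once. From $A\cdot F=0$ we get $A\cdot A=\pm1$, and so $A\cdot A=1$. Then $\ex_{\pm c}(A)=3\mp c\cdot A$ is positive for at least one sign, and (3) holds.
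\end{proof}

\section{Appendix}\label{sec-appendix}

\begin{proof}[Proof of Corollary \ref{cor-two}]
Every characteristic class has $c^2\equiv\sigma(M)\pmod 8$, so $m(c)\equiv\frac12(\chi+\sigma)=1-b_1+b_2^+\pmod2$. Fix a surface representing $a$. By Theorem \ref{thm-exist}, it is enough to find characteristic classes with $m(c)=m$ and with $c\cdot a$ arbitrarily negative. Since $m(-c)=m(c)$, we only need $c\cdot a$ to be unbounded.

An indefinite unimodular form has a primitive vector $z$ with $z\cdot z=0$. Characteristic classes are even on $z$, so by unimodularity there is one, $c_0$, with $c_0\cdot z=2$. For $x\cdot z=0$ and integers $N$ and $j$, put
\[ c=c_0+2Nx+2jz,\qquad\text{so that}\qquad c^2=(c_0+2Nx)^2+8j .\]
By the parity assumption, for each $N$ exactly one $j$ gives $m(c)=m$. For that $j$,
\[ c\cdot a=\text{constant}+2N\,x\cdot a-\bigl(N\,c_0\cdot x+N^2\,x\cdot x\bigr)\,z\cdot a .\]
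If $z\cdot a=0$, take $x=a$. Otherwise take $x$ orthogonal to $z$ with $x\cdot x\neq0$, which exists because $b_2\geq3$. In both cases $c\cdot a$ is a non-constant polynomial in $N$.
\end{proof}

\begin{proof}[Proof of Example \ref{ex-fake}]
In $\CP^2\#Y$, let $S$ be a line and $c=[S]$. Then $m(c)=2$ and $\ex_c(S)=2$, so Theorem \ref{thm-achiral} gives a pencil.

Now consider $Z\#Y$, which is not $\Sph4$. With the opposite orientation it has $b_2^+=0$, so only the orientation of $Z$ matters. It is not symplectic, by the argument of \cite{KMT}. Namely, the universal cover of $Y$ induces a finite cover with $120$ summands $Z$. The Seiberg--Witten invariants of this cover vanish, which is impossible for a symplectic manifold with $b_2^+>1$ by Taubes' theorem.

It remains to exclude (3). The canonical class $K$ of $Z$ has $K^2=9=2\chi+3\sigma$, and the form has rank one. So a class $c$ as in (3) has $c^2=1$, and $|K\cdot S|=3|c\cdot S|$ for every $S$.

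The group $\pi_1Z$ is infinite and residually finite, so $Z$ has a connected cover $\tilde Z$ of some finite degree $d>1$. This is a K\"ahler surface with $b_2^+\geq d$, so its canonical class is a Seiberg--Witten basic class. It remains basic on the cover $\tilde Z\#dY$ of $Z\#Y$, by \cite{KMT}. Let $S\cdot S>0$, and apply the adjunction inequality \cite[2.4.8]{GS} to each component of the preimage of $S$. Adding up and dividing by $d$ gives
\[ \chi(S)+S\cdot S\leq-|K\cdot S|\leq c\cdot S .\]
So (3) fails, and $Z\#Y$ has no achiral Lefschetz pencil.
\end{proof}

\end{document}
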